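\documentclass[leqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{ppn}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}
\def\C{\mathbb{C}}\def\Q{\mathbb{Q}}\def\F{\mathbb{F}}\def\Z{\mathbb{Z}}\def\R{\mathbb{R}}
\def\ol#1{\overline{#1}}\def\wt#1{\widetilde{#1}}\def\wh#1{\widehat{#1}}
\def\ot{\otimes}\def\L{\Lambda}\def\G{\Gamma}\def\s{\sigma}\def\t{\tau}
\def\g{\mathfrak{g}}\def\p{\mathfrak{p}}\def\fo{\mathfrak{o}}\def\fz{\mathfrak{z}}\def\cO{\mathcal{O}}
\def\Gal{\operatorname{Gal}}\def\Fil{\operatorname{Fil}}\def\Lie{\operatorname{Lie}}
\def\End{\operatorname{End}}\def\GL{\mathrm{GL}}\def\ssr{\operatorname{ssrk}}\def\dv{\operatorname{div}}

\begin{document}

\title{Finiteness of hypergeometric identities over finite fields}
\author{Claude}
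\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an identity between multiplicative character sums on varieties over a number field has only finitely many sporadic instances. That is, the rational parameters for which it holds at almost all primes come, with finitely many exceptions, from finitely many identities valid for free characters. Similarly, the closed-form evaluations of a finite ${}_nF_{n-1}$ at a given argument fall into finitely many linear families. No condition is imposed on the denominators. An application to the Galois images of hypergeometric motives is included.
\end{abstract}

\subjclass[2020]{11T24, 11F80, 14F30, 33C20}
\keywords{Hypergeometric functions, Character sums, Galois representations}
\maketitle

\section{Introduction}

Recall that the formulas of Kummer, Dixon, Watson and Whipple evaluate a hypergeometric series at a fixed argument, provided that its parameters satisfy a few linear equations. Their finite analogues, and those of many transformation and product formulas, are found in Greene \cite{greene}, McCarthy \cite{mccarthy} and Otsubo \cite{otsubo}. They have the same shape: the characters satisfy a few monomial equations and are otherwise free. There are also formulas known only for characters of particular orders (see for example \cite{ono}). For the complex series, Rosen \cite{rosen} asks whether one such evaluation, with denominator $24$, belongs to a family.

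One would like to know whether the list of all formulas of a given form is finite. We prove that it is, for hypergeometric functions and for multiplicative character sums in general.

Let $K\subset\ol\Q\subset\C$ be a number field, $X$ a scheme of finite type over $\cO_K$, and $f_1,\dots,f_r$ units on $X$. For a finite field $\kappa$ over $\cO_K$ and an $r$-tuple $\eta$ of characters of $\kappa^*$, put
$$S(\kappa;\eta)=\sum_{x\in X(\kappa)}\eta_1(f_1(x))\cdots\eta_r(f_r(x)).$$
A \emph{character sum} is an integral linear combination of such functions. Character sums form a ring, stable under complex conjugation and under monomial substitutions in $\eta$. For $\lambda\in K^*$ it contains, apart from finitely many characteristics,
\begin{equation}\label{hyp}
\sum_{\lambda t_1\cdots t_n=1}\ \prod_{i=1}^n\alpha_i(t_i)\,\ol\alpha_i\beta_i(1-t_i).
\end{equation}
If $\alpha_i\ne\beta_i$, this is Otsubo's $F(\boldsymbol\alpha,\boldsymbol\beta;\lambda)$ up to a sign and a product of Jacobi sums \cite[\S3.1]{otsubo}. Hence a polynomial identity among such values and Jacobi sums can be written as $S=0$. So can an identity required for all values of a variable, by summing the squared absolute value over that variable.

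Put $P_r=(\Q/\Z)^r$. For $\chi\in P_r$ of order $N$, put $K(\chi)=K(\mu_N)$. Let $\p\nmid N$ be a prime of a number field containing $K(\chi)$, with residue field $\kappa$ of $q$ elements. Then $\chi$ defines the power residue symbols $\eta_i(u)\equiv u^{(q-1)\chi_i}\pmod\p$, and we write $S(\chi,\p)=S(\kappa;\eta)$. We call $\chi$ a \emph{solution} of $S$ if $S(\chi,\p)=0$ for all but finitely many primes of some finite cyclotomic extension of $K(\chi)$.

A \emph{linear family} is a subset $\chi_0+AP_k\subset P_r$, where $A$ is an integer $r\times k$ matrix of rank $k$. The pair $(\chi_0,A)$ is a \emph{parametric identity} for $S$ if there are a number field $K_1\supset K(\chi_0)$, an integer $Q\ge1$ and a finite set $\Xi\subset\Z^k\setminus\{0\}$ such that
$$S(\kappa;\chi_0\,\eta^A)=0$$
for every finite field $\kappa$ over $\cO_{K_1}[1/Q]$ and every $k$-tuple $\eta$ of characters with $\eta^\xi\neq1$ for all $\xi\in\Xi$. Its \emph{instances} are the points $\chi_0+A\chi'$ with $\xi\chi'\ne0$ for all $\xi\in\Xi$.

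\begin{thm}\label{A}
Every character sum $S$ has finitely many parametric identities such that all but finitely many solutions of $S$ are instances of them.
\end{thm}

In an evaluation formula, the right-hand side is not prescribed. We say that $S$ has a \emph{closed form} at $\chi$ if, at almost all primes of some number field, $S(\chi,\p)$ is a fixed integral linear combination of algebraic Hecke characters. This includes any combination of products of Jacobi sums, with no bound on their number or their orders.

\begin{thm}\label{B}
The set of $\chi$ at which a character sum has a closed form is a finite Boolean combination of linear families. For two character sums $S_1$, $S_2$, the same is true of the set of $\chi$ such that $S_1(\chi,\p)=\psi(\p)S_2(\chi,\p)$ at almost all primes of some number field, for some algebraic Hecke character $\psi$.
\end{thm}

Both theorems follow from Theorem \ref{rank}, which says that the rank of the Galois image is constant outside finitely many proper linear families. For the sum \eqref{hyp} we determine this image.

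\begin{thm}\label{C}
Let $n\ge2$ and $\lambda\in\ol\Q^*$. Put $n'=n$ if $\lambda\ne1$ and $n'=n-1$ if $\lambda=1$. There is a constant $B$ with the following property. If $(\alpha,\beta)\in P_{2n}$ satisfies no non-trivial linear relation with integer coefficients bounded by $B$, then for every $\ell$ the $\ell$-adic representation attached to \eqref{hyp} has Zariski dense image in $\GL_{n'}$.
\end{thm}

The constants depend on the varieties, in particular on $\lambda$, and we do not make them effective. Sums involving an additive character, such as confluent hypergeometric functions, are not treated.

The closest earlier results concern the coincidences between Jacobi sums of Fermat curves, determined by Koblitz--Rohrlich \cite{kr} and Aoki \cite{aoki}. There the representations have rank one, and the problem is one about fractional parts. In higher rank, Gabber--Loeser \cite{gl} attach a Tannakian group to a character sum. Katz \cite{katz} and Forey--Fres\'an--Kowalski \cite{ffk} prove equidistribution in this group as the characters vary. This controls identities which hold for a positive proportion of the characters, whereas the solutions in Theorem \ref{A} may be arbitrarily sparse. Characters of $\ell$-power order can be studied by $\ell$-adic interpolation, as in Ellenberg \cite{ellenberg}, but this does not apply to varying prime orders. If the parameters are fixed and the argument varies, the counterpart of our results is the open image theorem of Cadoret--Tamagawa \cite{ct}.

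Our method is $p$-adic. A Galois-stable line gives a line in de Rham cohomology at every conjugate of $\chi$. Frobenius carries the line at $\chi$ to the line at $p\chi$, by a rule which modulo $p$ depends only on a few $p$-adic digits of $\chi$. The next digit is essentially free, and it acts through the contiguity relations. Hence the line rarely lies in a proper step of the Hodge filtration, while purity forces it to do so often. The dependence on digits is a form of the Boyarsky principle of Dwork \cite{dwork}. The divided Frobenius is that of Fontaine--Laffaille \cite{fl}, and the use of purity goes back to Faltings (cf. \cite{lv}). The comparison of Tannakian and Galois groups is modelled on Lawrence--Sawin \cite{ls}.

Section 2 fixes the setting. Section 3 studies the group of the contiguity relations, and Section 4 contains the argument with digits. In Section 5 we determine the rank of the Galois image. Theorems \ref{A} and \ref{B} are deduced in Section 6, and Theorem \ref{C} in Section 7.

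\section{Definitions}

For each prime $\ell$ we fix an isomorphism $\C\simeq\ol\Q_\ell$. We write $\Gal_K=\Gal(\ol\Q/K)$.

\subsection{General parameters}

A statement holds for \emph{general} $\chi\in P_r$ if it holds outside finitely many proper linear families. A sequence $(\chi_i)$ is \emph{generic} if for each $\xi\in\Z^r\setminus\{0\}$ we have $\xi\chi_i\ne0$ for large $i$. The order of $\xi\chi_i$ then tends to infinity. A statement holds for general $\chi$ if and only if no generic sequence consists of counterexamples.

Let $\theta\in\Q/\Z$ have order $n$, and let $b$ be uniformly distributed on a coset of a subgroup of index $J$ in $\wh\Z^*$. The bound for Gauss sums gives
\begin{equation}\label{gauss}
\bigl|\mathbb E\,e^{2\pi ib\theta}\bigr|\le J\sqrt n/\varphi(n).
\end{equation}
Thus, for a generic sequence and bounded $J$, the points $b\chi_i$ become equidistributed in $\R^r/\Z^r$.

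\subsection{Data}

\begin{dfn}
A \emph{datum} in $r$ parameters over $K$ consists of
\begin{itemize}
\item a smooth projective scheme $\ol X$ of pure dimension $d$, and a strict normal crossing divisor $D=\bigcup D_j$ with complement $X$;
\item units $f_1,\dots,f_r$ on $X$;
\item a $\mu_{N_0}$-torsor on $X$, given by the $N_0$th root of a rational function $f_0$, where $\mu_{N_0}\subset K$.
\end{itemize}
We write $f^s=f_0^{1/N_0}f_1^{s_1}\cdots f_r^{s_r}$ and $l_j(s)=\operatorname{ord}_{D_j}f^s$. We require that no $l_j$ be a constant integer.
\end{dfn}

The hyperplanes $l_j=n$ with $n\in\Z$ are the \emph{walls}. A point on no wall is \emph{non-resonant}. The components of the non-resonant part of $\R^r$ are the \emph{chambers}. There are finitely many chambers modulo $\Z^r$.

We use three operations on data. The \emph{power} $X^n$ carries the functions $\prod_kf_i(x_k)$. The finitely many \emph{conjugates} are obtained by replacing $f_0$ with $f_0^b$, for $b\in(\Z/N_0)^*$. For a non-resonant rational point $\chi$ and a lattice $\L\subset\Z^r$ with basis $m_1,\dots,m_k$, the \emph{restriction} to $(\chi,\L)$ is the datum over $K(\chi)$ with the torsor $f^\chi$ and the units $\prod_if_i^{m_{1i}},\dots,\prod_if_i^{m_{ki}}$.

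\subsection{Galois representations}

For non-resonant $\chi\in P_r$, let $\mathcal L_\chi$ be the Kummer sheaf of $f^\chi$, and put $V_\chi=H^*(X_{\ol\Q},\mathcal L_\chi)$, with coefficients in $\ol\Q_\ell$. The local monodromy along each $D_j$ is non-trivial, so $V_\chi$ is also the cohomology with compact support. Hence it is pure in each degree, and the characteristic polynomials of Frobenius do not depend on $\ell$. It is de Rham, being a summand of the cohomology of a cyclic cover of $X$.

Let $\rho_\chi$ be the representation of $\Gal_{K(\chi)}$ on $V_\chi$. Let $\G_\chi$ be the \emph{identity component} of the Zariski closure of its image. We do not assume that $\G_\chi$ is reductive. The semisimple rank $\ssr$ of a connected group is the rank of its quotient by the radical.

Recall that a de Rham character is an algebraic Hecke character, and that it has finite order if all its Hodge weights vanish \cite[Ch.~III]{serre}. If it is pure of weight $0$, then its Hodge weights at all embeddings have sum $0$.

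\begin{lem}[Serre, Hui \cite{hui}]\label{indep}
The rank and the semisimple rank of $\G_\chi$ are independent of $\ell$.
\end{lem}

\begin{proof}
The rank is the dimension of the Zariski closure of the set of characteristic polynomials of Frobenius. The difference of the two ranks is the rank of the character group of $\G_\chi$. These characters are Hecke characters. A Hecke character $\psi$ has a positive power which factors through $\G_\chi$ if and only if the groups of $V_\chi\oplus\psi$ and of $V_\chi$ have the same rank. This condition is independent of $\ell$.
\end{proof}

\section{Contiguity groups}

\subsection{De Rham cohomology}

Choose a model of the datum with good reduction over $\fo=\cO_K[1/Q]$, and put $F=\ol\Q(s_1,\dots,s_r)$. For $x$ in a chamber, define the $\fo[s]$-module
$$M_x=\mathbb H^*\bigl(\ol X,\ \Omega^\bullet(\log D)(\lfloor\dv f^x\rfloor)[s],\ d+d\log f^s\bigr),$$
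with the filtration $\Fil_x$ by the degree of forms. It depends only on the chamber. For $k\in\Z^r$, the \emph{contiguity operator}
$$\t_k\,\omega(s)=f_1^{k_1}\cdots f_r^{k_r}\,\omega(s+k)$$
maps $M_{x+k}$ isomorphically to $M_x$.

\begin{lem}\label{lattice}
After enlarging $Q$, the following hold.
\begin{enumerate}
\item $M_x$ and its graded pieces are free, and commute with base change. The fibre $M(y)$ at a rational point $y$ of the chamber is the de Rham realization of $f^y$, with its Hodge filtration.
\item $M_x$ and $M_{x'}$ are canonically isomorphic after inverting the $l_j(s)-n$ whose walls separate $x$ from $x'$. In particular, they span the same $F$-vector space $M_F$.
\item Let $r\ge1$, and let $\cO_\infty\subset F$ be the ring of functions of degree at most $0$. Then $M_F$ has a $\t$-stable $\cO_\infty$-lattice $M_\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) We may assume that the $E_1$-term of the spectral sequence is free. At a rational point of the chamber we obtain the Hodge spectral sequence of an eigenspace for a cyclic cover, which degenerates \cite[Theorem 3.2]{ev}. These points are Zariski dense, so the differentials vanish one after another.

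(ii) Raise the coefficient of $D_j$ from $n-1$ to $n$. On the quotient complex, the residue along $D_j$ is a homotopy from $l_j(s)-n$ to zero (cf. \cite[\S2]{ev}).

(iii) Put $z=1/s_1$ and take the subcomplex over $\cO_\infty$ in which the $a$-forms are multiplied by $z^{-a}$. The element $z(l_j(s)-n)$ is a unit if $l_j$ is not constant. By the same homotopy, the image of its cohomology in $M_F$ is independent of $x$. Hence it is $\t$-stable.
\end{proof}

\subsection{The group}

Let $R$ be obtained from $\ol\Q[s]$ by inverting all $l_j(s)-n$, and put $M=M_x\ot R$. No non-zero proper ideal of $R$ is stable under $\Z^r$. So the finitely generated $R$-modules with a semilinear action of $\Z^r$ are projective. They form a Tannakian category over $\ol\Q$, and each non-resonant point gives a fibre functor. The subobjects of $M$ correspond to the $\t$-stable subspaces of $M_F$. The \emph{contiguity group} $G$ is the Tannakian group of $M$.

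Adding a second copy of $X$ on which all the $f_i$ are inverted, we assume that $M$ is self-dual by Poincar\'e duality. This does not change the semisimple rank of $\G_\chi$. Then $H^{2d}(X^2)(d)$ is the algebra of endomorphisms preserving the degree. A \emph{tensor space} is a finite direct sum of Tate twists of groups $H^i(X^n)$, $n\ge0$, in any realization.

\begin{lem}\label{conn}
A finite extension of $F$ to which the action of $\Z^r$ extends is equal to $F$. For a suitable $m\ge1$, the contiguity group for the lattice $m\Z^r$ is connected, and does not change if $m$ is replaced with a multiple.
\end{lem}

\begin{proof}
The branch locus of such an extension in $\mathbb A^r$ is stable under $\Z^r$, hence empty, and $\mathbb A^r$ is simply connected. The groups for $m!\,\Z^r$ form a decreasing sequence, which is eventually constant. The functions on the component group define a finite \'etale $F$-algebra with an action of the lattice. This algebra is split, so it becomes a trivial object for a sublattice of finite index.
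\end{proof}

We call the datum \emph{normalized} if $m=1$ has these properties. This is achieved by replacing $f_1,\dots,f_r$ with their $m$th powers, that is, by writing $\chi=m\chi'$.

Let $Z\subset X$ be defined by $f_1=\dots=f_r=1$. Let $H_Z^*$ be the cohomology of $X$ with support in $Z$ and coefficients in $f_0^{1/N_0}$. Since $f_i-1$ is locally nilpotent on sections supported in $Z$, multiplication by $\prod_{i\ge1}f_i^{-s_i}$ defines a map $\gamma$ from $H_Z^*$ to the $\t$-invariants of $M$.

\begin{ppn}\label{support}
The object $M$ is semisimple, and every invariant of $M$ is in the image of $\gamma$.
\end{ppn}

\begin{proof}
Embed the torsor as an open subset of a smooth variety $\wt X$, to which $(f_1,\dots,f_r)$ extends as a projective morphism $\wt f$ to $\mathbb G_m^r$. Let $\wt M$ be the cohomology of $(\Omega^\bullet_{\wt X}[s],d+\sum s_i\,d\log f_i)$. The map $\wt M_F\to M_F$ is surjective. Indeed, at a very general complex point, the isomorphism $H_c^*(X)\to H^*(X)$ factors through $H^*(\wt X)$. So it suffices to prove both statements for $\wt M_F$.

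The ring $\ol\Q[s]\rtimes\Z^r$ is the ring of differential operators on $\mathbb G_m^r$, and $\wt M$ is the cohomology of $\wt f_+\cO$ (cf. \cite{los}). By the decomposition theorem \cite{saito}, $\wt f_+\cO$ is a sum of shifts of simple modules. For a simple module $N$, either $N_F=0$, or $N_F$ is a simple object and $N$ is its unique simple submodule over $\ol\Q[s]\rtimes\Z^r$. Hence $\wt M_F$ is semisimple. Its invariants come from the summands isomorphic to $\ol\Q[s]$, which is the simple module supported at $1$. Such a summand is its own local cohomology at $1$, so it lies in the span of the image of $\gamma$.
\end{proof}

The proposition applies to every $X^n$. Hence $G$ is reductive, and it is the group fixing the images of $\gamma$ in all the tensor powers.

\subsection{Comparison with Galois representations}

The Kummer covers have a canonical section over $Z$. So in \'etale and Betti cohomology too there are maps $\gamma\colon H^*_Z\to V_\chi$, whose source is independent of $\chi$. Define $G\subset\GL(V_\chi)$ as the group fixing their images for all $X^n$. It corresponds to the contiguity group under the complex comparison isomorphisms. The images are stable under Galois and are Hodge substructures. So $G$ is normalized by Galois and by the Hodge cocharacter.

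Two fibre functors over $\C$ are isomorphic. Hence for non-resonant $\chi$, $\chi'$ there is an isomorphism $V_\chi\simeq V_{\chi'}$, unique up to $G$, which commutes with all the maps $\gamma$. We use it to identify the two spaces. Since $\gamma$ is Galois equivariant,
\begin{equation}\label{mod}
\rho_{\chi'}(g)\in\rho_\chi(g)\,G\qquad(g\in\Gal_{K(\chi,\chi')}).
\end{equation}
Conjugation by $g\in\Gal_K$ carries $V_\chi$, with its group $G$, to $V_{c\chi}$. Here $c\in\wh\Z^*$ is the cyclotomic character of $g$, or its inverse according to conventions.

The embeddings $\s\colon\ol\Q\to\ol\Q_\ell$ form a torsor under $\Gal_\Q$, so they carry a probability measure. Comparing $\s$ with the fixed embedding on the roots of unity gives a uniformly distributed element $b_\s\in\wh\Z^*$. The de Rham realization of $V_\chi$ at $\s$ is the fibre $M(y_\s)\ot_\s\ol\Q_\ell$ of the conjugate datum given by $b_\s$, where $y_\s\in[0,1)^r$ represents $b_\s\chi$. We use that the $\ell$-adic de Rham comparison isomorphism is functorial for pairs and compatible with products \cite{beilinson}, \cite{dn}. It therefore commutes with $\gamma$ and matches the groups $G$.

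For the rest of this section, the datum and its conjugates are normalized. Write $\g=\Lie G=\fz\oplus\bigoplus_a\g_a$, with $\fz$ the centre and $\g_a$ simple. By a \emph{piece} we mean one of the $\g_a$, or a $G$-isotypic component of the cohomology. Each piece is the image of a canonical $G$-invariant idempotent; for $\g_a$, take the orthogonal projection for the trace form. We enlarge $K$ so that the de Rham pieces of all the conjugates are defined over $K$.

\begin{lem}\label{label}
There is a subgroup $\Delta\subset\Gal_K$, open of index bounded independently of $\ell$, such that the de Rham piece corresponding at $\s$ to a given \'etale piece depends only on $\s\Delta$, and not on $\chi$. Its Hodge numbers depend only on $\s\Delta$ and the chamber of $y_\s$.
\end{lem}

\begin{proof}
The idempotents are the images under $\gamma$ of a finite set of classes modulo $\ker\gamma$. This set is independent of $\chi$ and is permuted by $\Gal_K$. Let $\Delta$ be the kernel of this action. The comparison isomorphism on the source of $\gamma$ does not involve $\chi$, which gives the first statement.

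The Hodge cocharacter commutes with the idempotents. So they preserve $\Fil_x$ at the rational points of the chamber, hence identically. Their ranks on the graded pieces are then constant.
\end{proof}

\subsection{Non-triviality of the Hodge filtration}

\begin{ppn}\label{hodge}
Let $U\ne0$ be a subobject of a tensor space $W$. Suppose that for some $j$, the Hodge filtration of $U(y)$ has its only jump at $j$, for every non-resonant rational $y$. Then $U$ contains a vector $w\neq0$ with $\t_kw=c^kw$ for all $k$, for some $c\in(\ol\Q^*)^r$.
\end{ppn}

In particular, every de Rham piece $\g_a$ has a non-trivial filtration on some chamber.

\begin{proof}
First suppose that $r=1$; here the datum need not be normalized. We show that $U$ has a basis of eigenvectors. In the proof of Proposition \ref{support}, a punctual summand gives an eigenvector and a Kummer summand gives zero. Any other summand corresponds to $j_*\mathbb V$, where $\mathbb V$ is an irreducible local system on an open subset of $\mathbb G_m$ which is not Kummer. It underlies a polarizable complex variation of Hodge structure \cite[1.13]{deligne}.

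Let $\mathbb V_t$ be its Kummer twist with exponent $t$. For almost all $t\in\Q/\Z$, the corresponding isotypic part of the cohomology of $\wt X$ is, as a Hodge structure, the tensor product of $H^1(\mathbb P^1,j_*\mathbb V_t)$ with a constant one \cite{zucker}, \cite{saito}. Morphisms of Hodge structures are strict. So if this summand occurred in $U$, the filtration of $H^1(\mathbb P^1,j_*\mathbb V_t)$ would have a single jump, independent of $t$.

Let $b\le a$ be the extreme Hodge indices of $\mathbb V$. Let $\mathcal E_t$ be the extension of $\Fil^a\mathbb V_t$ inside the Deligne lattice with exponents in $(-1,0]$. By \cite{zucker}, $H^0(\mathcal E_t\ot\Omega^1_{\mathbb P^1})$ embeds in $\Fil^{a+1}H^1$. The degree of $\mathcal E_t$ is the integral of the Chern form of $\Fil^a$, plus the sum of the absolute values of its exponents. On average over $t$, each exponent at $0$ or $\infty$ contributes $1/2$. Hence the average of
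$$\chi(\mathcal E_t\ot\Omega^1)=\deg\mathcal E_t-\operatorname{rank}\mathcal E_t$$
is the Chern integral plus the contribution of the points of $\mathbb G_m$. Both terms are non-negative, the first by Griffiths' curvature formula. If the first vanishes, then $\Fil^a$ is flat and $\mathbb V$ is unitary. If both vanish, then $\mathbb V$ extends to $\mathbb G_m$ and is Kummer.

So $a+1$ is a jump for $t$ in an interval. Applying this to the complex conjugate of $\mathbb V$, we find that $b$ is a jump for $t$ in an interval. This is a contradiction.

Still with $r=1$, let $w$ be an eigenvector in a tensor space. Let $o(t,x)$ be its order at $s=t$ with respect to $W_x$. By Lemma \ref{lattice}, $o(t,x)$ does not change while $x$ moves without crossing $t$. Also $o(t,x-k)=o(t+k,x)$, which is zero for large $|k|$. Hence $o(t,x)=0$ always. Apply this to a basis of eigenvectors of $U$ and to its exterior product. It follows that $U\cap W_x$ is spanned by this basis over $\ol\Q[s]$, and so is independent of $x$.

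For arbitrary $r$, consider the reflexive $\ol\Q[s]$-modules $U\cap W_x$. For two adjacent chambers they agree off the common wall. They also agree on a transversal rational line through a general rational point of the common facet, by the case $r=1$. So they are equal. Thus $U\cap W_x$ is a $\t$-stable finitely generated module. Its elements with a pole of order at most $n$ with respect to $W_\infty$ form a finite-dimensional $\t$-stable $\ol\Q$-space. This space is non-zero for large $n$, and it contains a common eigenvector.
\end{proof}

\subsection{Sublattices}

Let $\L\subset\Z^r$ be a lattice. An $F$-subspace of a tensor space is \emph{$\L$-periodic} if it is stable under $m\L$ for some $m\ge1$. Let $\g^\L\subset\End M_F$ be the stabilizer of all the $\L$-periodic subspaces. It kills the invariants, since it stabilizes their graphs, so $\g^\L\subset\g_F$. It is $\t$-stable, hence a subobject of $\g$, hence an ideal.

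\begin{lem}\label{sub}
There is $m\ge1$ such that, for every non-resonant rational $y$, the Lie algebra of the contiguity group of the restriction to $(y,m\L)$ is contained in $\g^\L(y)$.
\end{lem}

\begin{proof}
Finitely many periodic subspaces define $\g^\L$; let $m\L$ stabilize them. On a dense open set they are subbundles, and $\g^\L(y)$ is the stabilizer of their fibres. After a translation by $\Z^r$ we may assume that $y$ lies in this set. The subspaces then restrict to subobjects on $y+\L\ot\ol\Q$.
\end{proof}

\section{Galois-stable lines}

In this section $W=H^i(X)(m)$ for an arbitrary datum. Let $p>d+1$ be a prime which is split in $K$ and does not divide $QN_0$. We fix an embedding $K\to\Q_p$ and take $\ell=p$.

\subsection{Frobenius modulo $p$}

Let $x$ vary in a chamber $c$, with $px$ non-resonant. A wall $l_j=n$ with $n\equiv l_j(0)\pmod p$ is $p$ times another wall, because $p\equiv1\pmod{N_0}$. So $px$ crosses no such wall. By Lemma \ref{lattice} (ii), the localization of $W_{px}$ at the ideal $(p,s_1,\dots,s_r)$ depends only on $c$. Let $\ol W_c$ be its fibre over $\ol\F_p$.

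\begin{lem}\label{frob}
For $s\in\Z_p^r$ and $x\in c$ there is a linear map $\phi\colon W_x(s)\to W_{px}(ps)$ with $\phi(\Fil^h)\subset p^hW_{px}(ps)$. For each Hodge index $h$, the reduction
$$\phi_h(c,s)=p^{-h}\phi\colon\ \Fil^hW_x(s)\ot\ol\F_p\longrightarrow\ol W_c$$
depends only on $c$ and on $s$ modulo $p^{d+1}$. If $s=x$ is rational, then $\phi$ is the crystalline Frobenius of the cyclic cover.
\end{lem}

\begin{proof}
We may ignore the Tate twist. The line bundle with connection defining $W_x(s)$ is a logarithmic crystal, and $W_x(s)$ is its crystalline cohomology \cite{kato}. For a local logarithmic Frobenius lift $\Phi$, we have $\Phi^*f_i/f_i^p\equiv1\pmod p$ for $i\ge1$. The formula
$$\Phi^*(f_i^{s_i})=f_i^{ps_i}(\Phi^*f_i/f_i^p)^{s_i},$$
together with the lift of $\Phi$ to the torsor, is horizontal and compatible with changes of lift. Since $p\lfloor\,\cdot\,\rfloor\le\lfloor p\,\cdot\,\rfloor$, it maps the Frobenius pull-back of this crystal to the crystal defining $W_{px}(ps)$. Modulo $p^e$, the crystals and the map depend only on $s$ modulo $p^e$. Frobenius maps the $h$th divided power of the crystalline ideal into $(p^h)$ for $h<p$, which gives the divisibility.

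If $s=x$ is rational, the cover has degree prime to $p$. A toric resolution gives it a smooth normal crossing compactification over $\Z_p$, logarithmically \'etale over $\ol X$. The lift of $\Phi$ to it is given by the same formula.
\end{proof}

Let $\chi$ be non-resonant of order prime to $p$. Let a line in the \'etale realization of $W$ at $\chi$ be stable under $\G_\chi$. The representation $V_\chi$ is crystalline \cite{beilinson2}. A crystalline representation with finite image is unramified. So the line is stable under $\Gal_{K'}$ for a finite extension $K'$ of $K(\chi)$ unramified above $p$.

Each embedding $\omega\colon K'\to\ol\Q_p$ extending that of $K$ gives a point $y(\omega)\in[0,1)^r$ and a line in $W(y(\omega))\ot\ol\Q_p$. Here, and in the rest of the section, we replace the datum with the appropriate conjugate. Let $w(\omega)$ be a primitive integral generator of the line, and $h(\omega)$ its Hodge weight. Frobenius gives a permutation $\omega\mapsto\omega^+$ with $y(\omega^+)\equiv py(\omega)\pmod{\Z^r}$.

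\begin{lem}\label{line}
With the identification given by contiguity, $p^{-h(\omega)}\phi\,w(\omega)$ is a unit multiple of $w(\omega^+)$.
\end{lem}

\begin{proof}
It is an integral multiple by Lemma \ref{frob}. A crystalline character is weakly admissible, so the product of these multipliers along a cycle is a unit.
\end{proof}

\subsection{General position}

Consider a sequence of primes $p\to\infty$ as above. For each of them let $\Omega$ be a finite disjoint union of such sets of embeddings, with a probability measure invariant under $\omega\mapsto\omega^+$. Let $\mu$ be the law of $y(\omega)$ on $\R^r/\Z^r$. We suppress the index of the sequence.

Suppose that we are given a fixed lattice $\L\subset\Z^r$ and a sequence of rational subspaces $L\subset\R^r$ with the following properties.
\begin{enumerate}
\item[(a)] $\mu$ converges to the Haar measure.
\item[(b)] For every $A$, eventually $|\wh\mu(\xi)|\le p^{-A}$ for all $\xi\in\Z^r$ with $|\xi|\le p^A$ and $\xi|_L\ne0$.
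\item[(c)] $L$ is spanned by integer vectors of length $o(p)$. Each $\xi\in\Z^r$ with $\xi|_\L\ne0$ eventually satisfies $\xi|_L\ne0$.
\item[(d)] For each non-zero $P\in K[s]$, the value $P(y(\omega))$ is a $p$-adic unit with probability tending to $1$.
\end{enumerate}

\begin{ppn}\label{digits}
Let $U\subset W_F$ be a subspace defined over $K(s)$ which contains no non-zero $\L$-periodic subspace. Then the probability that $w(\omega)\in U(y(\omega))$ tends to $0$.
\end{ppn}

\begin{proof}
For $x\in\R^r/\Z^r$, let $x_n\in[0,1)^r$ represent $p^nx$. Let $c_n$ be its chamber, and let $k_n=px_{n-1}-x_n$ be the $n$th digit. If $x$ is rational and $p$-integral, and $n>d$, then
$$x_n\equiv s^{(n)}:=-k_n-pk_{n-1}-\dots-p^dk_{n-d}\pmod{p^{d+1}}.$$

\emph{Step 1.} Let $\nu$ be the convolution of $\mu$ with the Haar measure of $L/(L\cap\Z^r)$. It is invariant under translation by $L$ and under multiplication by $p$, and it converges to the Haar measure. We claim that, for fixed $n$, an event determined by $(c_j,k_j)_{j\le n}$ has the same probability for $\mu$ and $\nu$, up to $o(1)$.

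Convolve its characteristic function with a smooth bump function of width $p^{-n-1}$. This changes it only where some $x_j$ is within $O(1/p)$ of a wall or of the boundary of the cube. That set has measure $o(1)$ for both measures. The Fourier coefficients of the smoothed function with $|\xi|>p^{n+2}$ have total size $o(1)$. Finally, $\wh\nu(\xi)$ is $\wh\mu(\xi)$ if $\xi|_L=0$, and is $0$ otherwise. So the claim follows from (b).

In particular, for fixed $P\ne0$, we have $P(-k_n)\not\equiv0\pmod p$ with $\nu$-probability $1-o(1)$.

\emph{Step 2.} For a subspace $U'$ defined over $K(s)$, let $U'[n]\subset\ol W_{c_{n-1}}$ be the reduction of the intersection of $\t_{-k_n}U'$ with the local lattice. The operator $\t_{k_n}$ identifies $\ol W_{c_{n-1}}$ with the fibre of $W_{x_n}$ at $-k_n$ modulo $p$.

Finitely many given subspaces, with their sums and intersections, are subbundles over some $\fo[s][1/P]$, for all the chambers meeting the cube. Hence, with probability $1-o(1)$, the space $U'[n]$ is identified with the reduction of the fibre of $U'$, and
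\begin{equation}\label{cap}
U'[n]\cap U''[n]=(U'\cap U'')[n].
\end{equation}

Fix $m_0\ge1$. A \emph{pattern} consists of Hodge indices $h_n$ for $d<n\le d+m_0$, and a set of marked values of $n$ in this range. Given a pattern, define $E_n\subset\ol W_{c_{n-1}}$ as follows. The space $E_{d+1}$ is everything, and
$$E_{n+1}=\phi_{h_n}(c_n,s^{(n)})\bigl(E_n'\cap\Fil^{h_n}\bigr),\qquad
E_n'=\begin{cases}E_n\cap U[n]&\text{if $n$ is marked},\\E_n&\text{otherwise}.\end{cases}$$
The point is that $E_n$ depends only on $(c_j,k_j)_{j<n}$, and not on $k_n$.

\emph{Step 3.} We show that for every pattern, every $n$ and every $U'\subset U$ defined over $K(s)$,
\begin{equation}\label{rare}
\nu\bigl(0\ne E_n\subset U'[n]\bigr)\longrightarrow0.
\end{equation}
We use induction on $\dim U'$, the case $U'=0$ being trivial. Suppose that the probability is at least $\delta>0$ along a subsequence.

Let $\L'\subset\Z^r$ be the stabilizer of $U'$. By hypothesis $\L\not\subset\L'_\R$. By (c), there is an integer vector $u\in L$ of length $o(p)$ outside $\L'_\R$. Its image in $\R^r/\L'_\R$ has length bounded below. Let $v$ be a real multiple of $u$ whose image has length $2\sqrt r$. Then $|v|=o(p)$.

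Fix an integer $T>2/\delta$ and consider the points $x+tp^{-n}v$ for $t=0,\dots,T$. Each of them has law $\nu$. So for some $t<t'$, the event in \eqref{rare} occurs at both points with probability bounded below. After a translation we may take $t=0$.

For $j<n$, the point $x_j$ moves by $o(1)$. Hence, with probability $1-o(1)$, the two points have the same $(c_j,k_j)_{j<n}$, and so the same $E_n$. Their $n$th digits differ by an integer vector $e$ within $\sqrt r$ of $t'v$. The image of $e$ in $\R^r/\L'_\R$ is non-zero and bounded. So $e$ lies in one of finitely many non-zero classes modulo $\L'$.

Passing to a subsequence, we find a fixed $e\notin\L'$ such that
$$0\ne E_n\subset U'[n]\cap(\t_{-e}U')[n]$$
with probability bounded below. By \eqref{cap}, this contradicts the induction hypothesis for $U'\cap\t_{-e}U'$.

\emph{Step 4.} By Step 1, \eqref{rare} holds also for $\mu$. The number of patterns is bounded. So with probability $1-o(1)$, for all patterns at once, $\dim E_{n+1}<\dim E_n$ whenever $n$ is marked and $E_n\ne0$.

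Given $\omega$, let $\omega_n$ be its $n$th successor. Take $h_n=h(\omega_n)$, and mark $n$ if $w(\omega_n)\in U(y(\omega_n))$. By Lemma \ref{line}, with probability $1-o(1)$ each $E_n$ contains the reduction of $w(\omega_n)$, which is non-zero. Hence at most $\dim W$ values are marked. The measure on $\Omega$ is invariant, so the probability in the statement is at most $\dim W/m_0+o(1)$. Since $m_0$ is arbitrary, the proposition follows.
\end{proof}

\section{Galois images}

\subsection{Choice of primes}

The order of $\chi$ may be divisible by all the small primes, so $p$ must grow with $\chi$. The conjugates of $\chi$ are then equidistributed at the scale of $p$ only in certain directions. The following lemma selects them. For a saturated lattice $\L$, let $\mathbb T_\L\subset(\R^r/\Z^r)^2$ be the torus of pairs whose difference lies in $\L_\R/\L$.

\begin{lem}\label{primes}
Let $r\ge1$, and let $\chi$ run through a generic sequence, with orders $N$. After passing to a subsequence, there are a saturated lattice $\L\ne0$, subspaces $L$, and primes $p\nmid N$ split in $K$ and tending to infinity, with the following property.

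Let $n$ be the order of $\chi$ modulo $\L\ot\Q/\Z$. Let $b$ be uniform on a coset of a subgroup $J\subset\wh\Z^*$ of bounded index. Let $c$ be independent of $b$, and uniform on a subgroup of $J$ which is contained with bounded index in $\{c\equiv1\bmod n\}$. Then {\rm(a)--(d)} hold for $b\chi$ with $(\L,L)$, and for $(b\chi,bc\chi)\in\mathbb T_\L$ with $(\L^2,L^2)$, for all embeddings of $K$.

If every non-zero $\xi$ with $\xi\chi=0$ has length at least $N^{1/r}$, we may take $\L=\Z^r$.
\end{lem}

\begin{proof}
Let $m_1\le\dots\le m_r$ be the successive minima of the lattice $\{\xi\mid\xi\chi=0\}$, whose index is $N$. Put $e_0=\log\log N$ and $e_k=\max(e_0,\log m_k)$. Since $e_r/e_0\to\infty$, we may assume that $e_{k+1}/e_k\to\infty$ for a fixed $k<r$. Under the last hypothesis of the lemma we take $k=0$. Define $Y$ by $\log Y=\sqrt{e_ke_{k+1}}$.

Let $L\ne0$ be the common kernel of the first $k$ minimal vectors. By Cramer's rule it is spanned by integer vectors of length $Y^{o(1)}$. If $\xi|_L=0$, then $\xi\chi$ has order at most $m_1\cdots m_k=Y^{o(1)}$. If $\xi|_L\ne0$, its order is at least $m_{k+1}/|\xi|$, and $m_{k+1}$ exceeds every fixed power of $Y$.

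By a diagonal argument we may assume that each $\xi$ vanishes on $L$ either eventually always or eventually never. Let $\L$ be the common kernel of those of the first kind. Then eventually $L\subset\L_\R$, and $n=Y^{o(1)}$.

For any $p\in[Y,2Y]$, condition (c) is now clear, and (b) follows from \eqref{gauss}. For the pair, one fixes $b$ or $bc$; the other is then uniform on a coset of a subgroup of index $O(n)$. As for (a), consider a non-trivial character $(\xi,\xi')$ of $\mathbb T_\L$. If one of $\xi$, $\xi'$ is non-zero on $\L$, we use (b). Otherwise its value is $b(\xi+\xi')\chi$ with $\xi+\xi'\ne0$, and we use \eqref{gauss}.

For (d), it suffices to treat the pair with $b$ and $c$ uniform on the full groups, since the other laws have bounded density. By (a), a given non-zero polynomial vanishes at our point with probability $o(1)$. A non-zero value is a non-unit above only $O(\log N)$ primes. There are more than $(\log N)^2$ split primes in $[Y,2Y]$ which do not divide $N$. So (d) holds for the given polynomial on average over these $p$. A diagonal argument over all polynomials gives the choice of $p$.
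\end{proof}

\subsection{Simple factors}

Suppose that the datum and its conjugates are normalized. Take a sequence as in Lemma \ref{primes} and put $\ell=p$. Choose $m$ as in Lemma \ref{sub}, for all the conjugates. Let $G'\subset G\subset\GL(V_\chi)$ be the contiguity group of the restriction to $(\chi,m\L)$. Let $I$ be the set of $a$ such that $\Lie G'$ projects non-trivially to $\g_a$.

By Lemma \ref{sub}, for $a\in I$ and every $\s$, the de Rham piece corresponding to $\g_a$ lies in $\g^\L$. It therefore stabilizes every $\L$-periodic subspace.

\begin{ppn}\label{factor}
Eventually, $\g_a\subset\Lie\G_\chi$ for all $a\in I$.
\end{ppn}

\begin{proof}
Each step is proved by contradiction. We pass freely to subsequences, on which the conjugate datum, the de Rham pieces and the chamber that we use are fixed. We also fix the restriction of $\s$ to $K$. These choices are finite in number, so they only divide probabilities by a constant.

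Call $\s$ \emph{active} if the Hodge filtration of $\g_a$ at $\s$ is non-trivial. By Proposition \ref{hodge}, Lemma \ref{label} and \eqref{gauss}, the active embeddings have probability bounded below.

\emph{Step 1: $\G_\chi$ acts irreducibly on $\g_a$.} Suppose that a proper subspace of dimension $k>0$ is stable. It is not an ideal. So its determinant projects to a $\G_\chi$-stable line in the sum $\mathcal N$ of the non-trivial irreducible $\g_a$-submodules of $\bigwedge^k\g_a$.

This line is pure of weight $0$. Its Hodge weights $h(\s)$ are bounded integers with mean $0$, and they vanish if $\s$ is not active. So with probability bounded below, $\s$ is active and $h(\s)\ge0$. Thus, for some chamber on which the filtration is non-trivial, the line lies in $U=\mathcal N\cap\Fil^0_x$ with probability bounded below.

We check that $U$ contains no non-zero $\L$-periodic subspace. Such a subspace would be $\g_a$-stable. Specialize it to a general rational point of the chamber. There the filtration is defined by the Hodge cocharacter, which acts on $\mathcal N$ as a non-zero element of $\g_a$. On a non-zero submodule of $\mathcal N$ this element is non-zero and has trace $0$, so it has a negative eigenvalue. The submodule is therefore not contained in $\Fil^0$.

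Since $\mathcal N\subset H^{2dk}(X^{2k})(dk)$, this contradicts Proposition \ref{digits}.

\emph{Step 2: for distinct $a,a'\in I$, the $\G_\chi$-modules $\g_a$ and $\g_{a'}$ are not isomorphic.} Otherwise $\mathcal N=\g_a\ot\g_{a'}$ has a fixed vector, which lies in $\Fil^0$ at every $\s$. At an active $\s$ this is a proper subspace of $\mathcal N$. Now $\mathcal N$ is irreducible under $\g^\L$, so Proposition \ref{digits} gives a contradiction.

\emph{Step 3.} Put $\wt\g=\Lie\G_\chi+\g$ and $\mathfrak c=\wt\g/\bigoplus_{a\in I}\g_a$. \emph{Then no $\g_a$ with $a\in I$ is a composition factor of $\mathfrak c$.}

We consider representations up to isomorphism on an open subgroup of Galois. Let $g\in\Gal_{K(\mu_n)}$. Conjugation by $g$ carries $\mathfrak c$ to the corresponding space at $c\chi$, where $c\equiv1\bmod n$. The point $c\chi$ is a parameter of the restricted datum. So by \eqref{mod} for that datum, $\rho_\chi$ and $\rho_{c\chi}$ agree modulo $G'$. The identity component of $G'$ acts trivially on $\mathfrak c$, because $\Lie G'\subset\fz\oplus\bigoplus_{a\in I}\g_a$ and $\fz$ is central in $\wt\g$. Hence conjugation by $g$ permutes the composition factors of $\mathfrak c$.

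Suppose that $\g_a$ is one of them. Then its class is fixed by a subgroup of bounded index. For $c$ in the image of this subgroup, $\g_a$ at $\chi$ is isomorphic to a factor $\g_{a'}$ at $c\chi$ with $a'\in I$. We obtain a fixed vector in their tensor product.

Now use the datum $X^2\times X^2$ with parameters $(s,s')$, where $s'-s\in\L\ot\ol\Q$. Let $\Omega$ consist of the pairs $(c,\omega)$, with $c$ taken modulo $N$. By Lemma \ref{primes} it satisfies (a)--(d).

The external product $\g_a\boxtimes\g_{a'}$ has no non-zero proper $\L^2$-periodic subspace. Indeed, for every $e\ge1$, each factor is a simple module over $F\rtimes e\L$. An endomorphism of it has a periodic graph, so it commutes with $\g^\L$ and is a scalar in the fixed field $F^\L$. By the density theorem, the tensor product over $F^\L$ is simple, and so is its localization.

The fixed vector lies in $\Fil^0$, which is a proper subspace at active embeddings. This again contradicts Proposition \ref{digits}.

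\emph{Step 4.} By Step 1, $\Lie\G_\chi$ maps onto $\operatorname{Der}\g_a=\g_a$, and its intersection with $\g_a$ is $0$ or $\g_a$. If it were $0$, then $\g_a$ would be a composition factor of $\wt\g/\g_a$. Steps 2 and 3 exclude this.
\end{proof}

\subsection{The rank}

Fix a non-resonant $\chi^*$ and identify all the $V_\chi$ with $V_{\chi^*}$. By \eqref{mod}, the connected group $H^\sharp=\G_\chi G$ does not depend on $\chi$. Choose a number field $K_1\supset K(\chi^*)$ with $\rho_{\chi^*}(\Gal_{K_1})\subset\G_{\chi^*}$. Then $\rho_\chi(\Gal_{K_1(\chi)})\subset H^\sharp$ for all non-resonant $\chi$.

Let $X_0$ be the group of the characters of $H^\sharp$ which are trivial on every $\G_\chi$. It is saturated, so its common kernel $H$ is connected. Thus $\G_\chi\subset H\subset H^\sharp$, and $H^\sharp/H$ is a torus.

\begin{thm}\label{rank}
Suppose that the datum and its conjugates are normalized.
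\begin{enumerate}
\item For general $\chi$ and every $\ell$, the number $\ssr\G_\chi$ is the maximum of its values at the non-resonant points.
\item There is a prime $\ell$ such that, for general $\chi$, the group $\G_\chi$ has the same rank and the same semisimple rank as $H$.
\item For $1\ne\nu\in X_0$, the order of $\nu\circ\rho_\chi$ on $\Gal_{K_1(\mu_\infty)}$ tends to infinity along every generic sequence.
\end{enumerate}
\end{thm}

\begin{proof}
(i) The statement is unaffected by normalization, and by Lemma \ref{indep} it is independent of $\ell$. We prove it for all data by induction on $r$. The case $r=0$ is trivial.

Let the maximum be attained at $\chi_0$. Suppose that it is not attained along a generic sequence $\chi$, and apply Proposition \ref{factor}. If $\chi'\in\chi+\L\ot\Q/\Z$ is non-resonant, then \eqref{mod} for the restricted datum gives
$$\Lie\G_{\chi'}\subset\Lie\G_\chi+\Lie G'\subset\Lie\G_\chi+\fz.$$
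Hence $\ssr\G_{\chi'}\le\ssr\G_\chi$.

Write $\Z^r=\L\oplus\L'$, and take $\chi'=\chi_0+\chi''$ with $\chi''\in\L'\ot\Q/\Z$. Then $\chi''$ is a generic sequence for the restriction to $(\chi_0,\L')$, which has fewer parameters. By induction the maximum is eventually attained at $\chi'$, a contradiction.

(ii) We may assume $r\ge1$. For the sequence $\chi=(1,k,\dots,k^{r-1})/k^r$ we can take $\L=\Z^r$, so that $G'=G$. By Proposition \ref{factor}, there are a point and a prime $\ell$ for which $\G_\chi\supset[G,G]$. We fix this $\ell$. By (i), we have $\ssr\G_\chi=\ssr H^\sharp$ for general $\chi$. It remains to show that, for general $\chi$, every character $\nu$ of $H^\sharp$ trivial on $\G_\chi$ lies in $X_0$.

The determinants of the isotypic components generate a subgroup of finite index in the character group of $G$. So for some $e\ge1$,
\begin{equation}\label{char}
\nu^e=\delta\,\nu_0,
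\end{equation}
where $\delta$ is a monomial in these determinants and $\nu_0$ is trivial on $G$. By \eqref{mod}, the Hodge weights of $\nu_0\circ\rho_\chi$ do not depend on $\chi$. By Lemma \ref{label}, the Hodge weight of $\nu\circ\rho_\chi$ at $\s$ is then a function of the chamber of $y_\s$ and of the class of $\s$ modulo an open subgroup. One subgroup serves for all $\nu$, since the character group is finitely generated.

For general $\chi$, all pairs of a class and a chamber occur, by \eqref{gauss}. So if $\nu$ is trivial on $\G_\chi$, this function is zero. Then $\nu\circ\rho_{\chi'}$ has finite order for every non-resonant $\chi'$, that is, $\nu\in X_0$.

(iii) Write $\nu^e$ as in \eqref{char} and fix $\s$. The Hodge weight of $\delta\circ\rho_\chi$ at $\s$ is independent of $\chi$. By Proposition \ref{hodge}, the object of rank one corresponding to $\delta$ has a basis $w$ with $\t_kw=c^kw$. The point $c\in(\ol\Q^*)^r$ is not torsion. For otherwise $\delta$, and hence $\nu$, would be trivial on the connected group $G$, and $\nu$ would be trivial on $\G_\chi G=H^\sharp$.

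Add to the datum a component $\mathbb P^d$ with the constant functions $c_i$ and the trivial torsor, together with its dual. Its $H^0$ is isomorphic to the above object of rank one. The \'etale realization of this $H^0$ is the Kummer character $\varkappa_\chi$ of $\prod c_i^{\chi_i}$. By \eqref{mod} for the enlarged datum, the characters $(\nu^e\circ\rho_\chi)\varkappa_\chi^{-1}$ for $\chi$ and for $\chi^*$ agree on $\Gal_{K_1(c,\chi)}$. Hence there is a number field $K_2\supset K_1(c)$, independent of $\chi$, such that
$$\nu^e\circ\rho_\chi=\varkappa_\chi\quad\text{on }\Gal_{K_2(\chi)}.$$

The group $K_2^*$ is free modulo torsion. So there is a homomorphism $v\colon K_2^*\to\Z$ with $\xi=(v(c_i))_i\ne0$. The kernel of the map from $K_2^*/K_2^{*N}$ to the same group for $K_2(\mu_\infty)$ is killed by the number $w_0$ of roots of unity in $K_2$, by Sah's lemma. Therefore the order of $\varkappa_\chi$ over $K_2(\mu_\infty)$ is at least the order of $\xi\chi$ divided by $w_0$.
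\end{proof}

\section{Identities and closed forms}

\subsection{Reduction to a datum}

Let $S$ be a character sum, and let $\chi_0+AP_k$ be a linear family. Stratify the generic fibres of the schemes defining $S$, and enlarge $K$. We may then assume that each of them is smooth, with a strict normal crossing compactification.

Let $J$ be the set of $j$ such that $l_j$ is a constant integer on the family. The functions $f^A$ and the torsor $f^{\chi_0}$ extend to the complement of $\bigcup_{j\notin J}D_j$. By inclusion and exclusion, the sum over $X$ is an alternating sum of the sums over
$$\bigcap_{j\in J'}D_j\setminus\bigcup_{j\notin J}D_j\qquad(J'\subset J).$$
Each of these is a datum in $k$ parameters. Multiply them by projective spaces to equalize the dimensions, and take the disjoint union with the duals. Normalize this datum and its conjugates, which replaces $A$ with a multiple. The original cohomology groups are K\"unneth summands, and they are respected by the identifications in \eqref{mod}.

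Let $\ell$ be as in Theorem \ref{rank} (ii). By the trace formula there is a virtual character $t$ of $H^\sharp$ such that
\begin{equation}\label{trace}
S(\chi_0+A\chi,\p)=t\bigl(\rho_\chi(\mathrm{Frob}_\p)\bigr)
\end{equation}
for all non-resonant $\chi\in P_k$. Here $\p$ is any prime of a number field containing $K_1(\chi)$ which divides neither the order of $\chi$ nor a certain integer $Q$. The integer $Q$ is independent of $\chi$, because the sheaves are tame on a fixed normal crossing model.

\subsection{Proof of Theorem \ref{A}}

We show, by induction on $k$, that the conclusion holds for the solutions in a given linear family. This is trivial if $k=0$. It follows by induction if the solutions lie in finitely many proper subfamilies. Otherwise there is a generic sequence $\chi$ such that the points $\chi_0+A\chi$ are solutions. We claim that $t=0$.

We may divide $H^\sharp$ by its unipotent radical. By the Chebotarev theorem, $t$ vanishes on the Zariski closure $\G'$ of $\rho_\chi(\Gal_{K'})$, for some finite cyclotomic extension $K'$ of $K_1(\chi)$. By Theorem \ref{rank} (ii), the identity component of $\G'$ eventually contains a maximal torus $T$ of $H$. After a conjugation we may assume that $T$ is fixed. Let $T^\sharp$ be the product of $T$ and the connected centre of $H^\sharp$. It is a maximal torus of $H^\sharp$, and $T^\sharp/T=H^\sharp/H$.

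Let $C_\chi$ be the image of $\G'$ in $T^\sharp/T$, and let $e$ be the order of the Weyl group. Every component of $\G'$ contains an element normalizing $T$, and the $e$th power of this element lies in $T^\sharp$. Hence $\G'$ contains the inverse image in $T^\sharp$ of the group $C_\chi^e$ of $e$th powers.

By Theorem \ref{rank} (iii), a given non-trivial character of $T^\sharp$ is eventually non-trivial on this inverse image. So the finitely many weights occurring in $t$ eventually have distinct restrictions to it. By linear independence of characters, $t=0$.

Every $k$-tuple of characters of a finite field over $\cO_{K_1}[1/Q]$ is obtained from some $\chi$ and $\p$. Thus \eqref{trace} shows that $(\chi_0,A)$ is a parametric identity. For $\Xi$ we take $N_0$ times the non-zero linear parts of the $l_j$. The points of the family which are not instances lie in finitely many proper subfamilies, to which we apply the induction hypothesis. \qed

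\subsection{Proof of Theorem \ref{B}}

By induction on the dimension, it suffices to show that on each linear family, the property holds at general points or fails at general points. For general $\chi$, the groups $\G_\chi$ and $H$ have a common maximal torus $T$, by Theorem \ref{rank} (ii). Their derived groups also have a common maximal torus $T'\subset T$.

The characters of $\G_\chi$ are Hecke characters, and they correspond to the characters of $T/T'$. By the Chebotarev theorem and the independence of irreducible characters, $S$ has a closed form at $\chi_0+A\chi$ if and only if $t|_{\G_\chi}$ is a combination of characters of degree one. This means that all the weights of $t$ are trivial on $T'$.

Similarly, let $t_1$ and $t_2$ correspond to $S_1$ and $S_2$, for a common datum. The second property means that $t_1|_T$ is the product of $t_2|_T$ and a character of $T/T'$. Both conditions depend only on $H$. \qed

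\section{Hypergeometric representations}

We prove Theorem \ref{C}. Let $X\subset(\mathbb A^1\setminus\{0,1\})^n$ be defined by $\lambda t_1\cdots t_n=1$, and put
$$f^s=\prod_it_i^{a_i}(1-t_i)^{b_i-a_i}.$$
The units $t_i$ and $1-t_i$ embed $X$ as a smooth closed subvariety of a torus. So on any normal crossing compactification all the $l_j$ are non-constant. Since $X$ is affine, the cohomology is concentrated in degree $n-1$. Here $M$ denotes this cohomology group, without its dual.

By the proof of Lemma \ref{lattice} (iii), the lattice $M_\infty$ can be computed on $X$. Modulo $z$, the complex becomes the Koszul complex of $d\log f^s$ over the residue field $k$ of $\cO_\infty$. With a Lagrange multiplier $\theta$, the zeros of this form are given by
$$t_i=\frac{\theta+a_i}{\theta+b_i},\qquad\Theta(\theta):=\prod_i(\theta+b_i)-\lambda\prod_i(\theta+a_i)=0.$$
They are isolated, and $\deg\Theta=n'$. Hence $M$ has rank $n'$, and the reduction of $M_\infty$ is $k[\theta]/(\Theta)$. The contiguity operators act on it by multiplication by the corresponding units.

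The polynomial $\Theta$ has Galois group $S_{n'}$. Indeed, this is so over the field generated by the coefficients of the two products. There the group is generated by the inertia along the discriminant of $\Theta$, and adjoining the $a_i$ and $b_i$ is unramified along this divisor.

Moreover, for fixed $a_1\ne b_1$, a general set of roots of $\Theta$ can be prescribed. This only prescribes two values of the monic polynomial $\prod(\theta+a_i)$. So the values of $t_1$ at the $n'$ roots are algebraically independent.

Suppose that $n'\ge2$. Let $\t$ be the operator of the normalized datum which corresponds to a power $t_1^m$. On the reduction of $\End M_\infty$, its eigenvalues are the ratios of the values of $t_1^m$. So this reduction is the direct sum of the field $k(\theta)$, which is fixed, and a simple $k[\t]$-module without the eigenvalue $1$. It follows that $\End M=\mathcal B\oplus\mathcal E$, where $\mathcal E$ is simple, and $\mathcal B$ is the sum of the simple subobjects whose reductions have only the eigenvalue $1$.

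This $\mathcal B$ is a subalgebra whose reduction is a subfield of $k(\theta)$. By the primitive element theorem and Nakayama's lemma, $\mathcal B_F$ is a finite field extension of $F$. By Lemma \ref{conn} it is $F$. Hence $\mathfrak{sl}(M)$ is a simple object of dimension greater than one. So $\g$ projects onto it, and $G$ contains $\mathrm{SL}_{n'}$.

By Theorem \ref{rank} and Lemma \ref{indep}, for general $(\alpha,\beta)$ and every $\ell$, the Galois image has semisimple rank $n'-1$. A semisimple subgroup of $\GL_{n'}$ of this rank is $\mathrm{SL}_{n'}$. Finally, for every $n'\ge1$ the determinant has infinite order, because the weight $n-1$ is positive. Hence the image is Zariski dense in $\GL_{n'}$. \qed

\end{document}
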